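\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{example}{Example}
\newtheorem*{corollary}{Corollary}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}

\title{Quantum KdV, $\cW$-Algebras and Simple Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the local integrals of motion of the quantum KdV hierarchy have simple joint spectrum on every irreducible unitary highest weight representation of the Virasoro algebra with central charge $c>1$. More generally, for every simple Lie algebra, the local integrals of motion of Feigin--Frenkel generate a maximal commutative algebra of operators on each level of each Verma module of the $\cW$-algebra, and their joint eigenspaces there are lines. The highest weight is arbitrary. So is the coupling constant, apart from one value of its square when there are two root lengths. The proof degenerates the integrals of motion to vector fields on a space of arcs, and shows that these span the tangent space at an arc attached to a Coxeter element.
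\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $M(c,\Delta)$ be the Verma module of the Virasoro algebra with central charge $c$ and highest weight vector $v$ of weight $\Delta$, and let $L(c,\Delta)$ be its irreducible quotient. On both modules there acts a sequence of commuting operators $I_1,I_3,I_5,\ldots$, the quantum KdV charges, \cite{SY,EY,FF1,BLZ1}. The charge $I_{2k-1}$ is the integral over the circle of a differential polynomial $T^k+\cdots$ in the stress tensor. The first two are
\[
I_1=L_0-\frac{c}{24},\qquad I_3=2\sum_{m>0}L_{-m}L_m+L_0^2-\frac{c+2}{12}L_0+\frac{c(5c+22)}{2880}.
\]
Each charge preserves the level $n$ subspace $M(c,\Delta)_n$, whose dimension is the number $p(n)$ of partitions of $n$.

\subsection{}
The problem we address is whether the charges form a complete set of commuting observables: is a joint eigenvector determined, up to a scalar, by its eigenvalues? A positive answer is implicit whenever one speaks of \emph{the} KdV eigenbasis, as in work on thermalisation in conformal field theories with $c>1$, \cite{DP,MNRT}. It is also what one expects from the conjectures of Bazhanov--Lukyanov--Zamolodchikov and Feigin--Frenkel, which match the eigenvectors with certain differential operators, \cite{BLZ2,FF2,CM}.

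\subsection{}\label{intro:results}
We obtain the following answers.
\begin{itemize}
\item For all $c,\Delta\in\CC$, every joint eigenvector in $M(c,\Delta)_n$ involves the basis vector $L_{-1}^nv$ with non-zero coefficient. Hence every joint eigenspace is a line.
\item For all $c,\Delta\in\CC$, the charges $I_3,\ldots,I_{2n-1}$ generate a maximal commutative subalgebra of $\End M(c,\Delta)_n$. It has as a basis the $p(n)$ monomials $\prod_jI_{2k_j-1}$ with $k_j\ge2$ and $\sum_jk_j\le n$.
\item For all $c>1$ and $\Delta\ge0$, the charges have simple joint spectrum on $L(c,\Delta)$. This includes the vacuum module.
\end{itemize}
By the second statement, any operator commuting with the local charges, for instance a non-local integral of motion from \cite{BLZ1}, acts on each level as a polynomial in them.

\subsection{}
The Virasoro algebra is the $\cW$-algebra of $\mathfrak{sl}_2$. For any simple Lie algebra $\fg$, Feigin and Frenkel constructed commuting local integrals of motion in the $\cW$-algebra of $\fg$, for generic values of a coupling constant $\gamma$, \cite{FF1}. These are the conserved charges of quantum affine Toda theory. We work in this generality throughout. Theorem~\ref{main} extends the first two statements above to every $\fg$, and Theorem~\ref{unitary} gives simple spectrum on all unitary Verma modules.

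\subsection{}
For finite Gaudin models, cyclicity and simple spectrum are theorems of Mukhin--Tarasov--Varchenko \cite{MTV} and Feigin--Frenkel--Rybnikov \cite{FFR}. Such theorems make it possible to follow eigenlines along real paths, as in \cite{HKRW}. Quantum KdV is an affine analogue of these models, \cite{FF2}.

Its spectrum has been studied at low levels and in asymptotic regimes, see for example \cite{BLZ2,CM,DKPS}. Asymptotic information can separate eigenvalues for generic parameters, but it does not rule out coincidences at a given $(c,\Delta)$. The intermediate long wave hierarchy, a deformation of KdV, is related to quantum cohomology, where the unit is a cyclic vector; KdV, however, sits at a pole of that family, \cite{MO,Li}. We know of no earlier proof of the statements in \ref{intro:results}.

\subsection{}
The overall strategy is that of \cite{FFR}: find a cyclic vector by passing to an associated graded module, and then use a Hermitian form. Here the associated graded of a Verma module is the ring of functions on arcs in $\fh/W$, where $\fh$ is a Cartan subalgebra and $W$ the Weyl group. The integrals of motion become the vector fields of a dispersionless hierarchy. We show that these span the tangent space at one particular arc. For the Virasoro algebra, evaluation at that arc is pairing with Gaiotto's Whittaker vector \cite{Ga}.

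To treat special as well as generic $\gamma$, we must show that the leading term of an integral of motion never degenerates. We do this by deriving a linear differential equation for it. The same equation governs Dubrovin's twisted periods, \cite{Du,FS}. Neither the Bethe ansatz nor any conjectural description of the spectrum is used.

\subsection{}
Some cases remain open. For the Virasoro algebra we do not treat the irreducible unitary modules with $c<1$, or those with $c=1$ and $4\Delta$ the square of an integer. In higher rank we treat only Verma modules, and if $\fg$ is not simply laced we exclude one positive rational value of $\gamma^2$.

\subsection{}
Sections 2 and 3 collect what we need about $\cW$-algebras, their integrals of motion and their Verma modules. The main theorem is formulated in Section 4. Section 5 analyses leading terms and Section 6 completes the proof. Section 7 contains the applications to unitary modules and to quantum KdV.

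\section{Setup}

\subsection{Root Data}\label{roots}
Let $\fg$ be a complex simple Lie algebra of rank $r$, with Cartan subalgebra $\fh$, Weyl group $W$, highest root $\theta$ and Coxeter number $h$. We identify $\fh$ with $\fh^*$ using the invariant form with $|\theta|^2=2$, and write $a(y)=(a,y)$. The reflection in a root $\alpha$ is $\sigma_\alpha$, and $\fh_\reg$ is the complement of the root hyperplanes.

Choose homogeneous generators $P_1,\ldots,P_r$ of $\CC[\fh]^W$, of degrees $d_i=e_i+1$ in increasing order. Then $e_i+e_{r+1-i}=h$, and $1\le e_i\le h-1$, with $e_i=h-1$ only for $i=r$. Let $\Lambda\in\fh$ be an eigenvector of a Coxeter element with eigenvalue a primitive $h$th root of unity. It lies in $\fh_\reg$, \cite{Ko}, so the gradients $\nabla P_i(\Lambda)$ form a basis of $\fh$. Invariance forces $P_i(\Lambda)=0$ for $i<r$, and we scale $\Lambda$ so that $P_r(\Lambda)=1$.

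\subsection{Differential Polynomials}
Let $\pi$ be the ring of polynomials in $\fh$-valued variables $x,x',x'',\ldots$, with the derivation $\partial x^{(m)}=x^{(m+1)}$. The \emph{degree} of a monomial is its number of factors. Its \emph{weight} is its degree plus its total number of derivatives. Let $\pi^{\le d}$ be the span of the monomials of degree at most $d$. When an element $A$ is regarded as a member of $\pi^{\le d}$, we write $\bar A$ for its component of degree $d$.

Let $\pi_\reg$ be obtained from $\pi$ by inverting $\alpha(x)$ for all roots $\alpha$. A derivation of $\pi$ or $\pi_\reg$ is \emph{evolutionary} if it commutes with $\partial$; it is then determined by its value on $x$. The variational derivative
\[
\delta A=\sum_{m\ge0}(-\partial)^m\nabla_{x^{(m)}}A
\]
vanishes on total derivatives. Conversely, in any ring of differential polynomials, an element with zero constant term and zero variational derivative is a total derivative.

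\subsection{The Heisenberg Vertex Algebra}\label{wick}
The space $\pi$ is a vertex algebra with translation operator $\partial$, generated by the elements $a(x)$, $a\in\fh$. Their only non-zero non-negative product is $a(x)_{(1)}b(x)=(a,b)$. By Wick's theorem, if $A\in\pi^{\le d}$ and $B\in\pi^{\le e}$ then
\begin{equation}\label{eq:wick}
A_{(-1)}B-AB\in\pi^{\le d+e-2},\qquad A_{(j)}B\in\pi^{\le d+e-2}\quad(j\ge0).
\end{equation}
Moreover, the component of degree $d+e-2$ of $A_{(0)}B$ is the image of $\bar B$ under the evolutionary derivation $x\mapsto\partial\,\delta\bar A$.

\subsection{$\cW$-Algebras}\label{walg}
For $\gamma\in\CC^\times$ and a root $\alpha$, put
\[
q_\alpha=\frac\gamma2-\frac1{\gamma|\alpha|^2},\qquad T_\alpha=\frac{\alpha(x)^2}{2|\alpha|^2}+q_\alpha\,\alpha(x').
\]
Then $T_\alpha$ is a Virasoro vector. Let $\cV_\alpha\subset\pi$ be the vertex subalgebra generated by $T_\alpha$ and the $b(x)$ with $b\perp\alpha$. Below, \emph{generic} means outside a countable set. We recall the free field realisation of the principal $\cW$-algebra.

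\begin{theorem}[{\cite[\S4.6]{FF1}, \cite[Chapter 15]{FB}, \cite{Ar2}}]
There are elements $J^1,\ldots,J^r\in\pi[\gamma^{\pm1}]$, where $J^i$ has weight $d_i$ and its component of degree $d_i$ is $P_i(x)$, with the following property. For each $\gamma\in\CC^\times$, the ordered, normally ordered monomials in the $\partial^mJ^i$ span a vertex subalgebra $\cW\subset\pi$, isomorphic to the principal $\cW$-algebra of $\fg$ at level $\gamma^{-2}-h^\vee$. For generic $\gamma$ it is the intersection of the $\cV_\alpha$ over the simple roots $\alpha$.
\end{theorem}

Let $\cU$ be either $\cW$ or one of the $\cV_\alpha$. It has $r$ generators, whose top components $y_1,\ldots,y_r\in\CC[\fh]$ have non-zero Jacobian. The $\partial^my_i$ are therefore algebraically independent. So the ordered, normally ordered monomials in the derivatives of the generators form a basis of $\cU$. We call them \emph{PBW monomials}. Those of degree at most $d$ span $\cU^{\le d}=\cU\cap\pi^{\le d}$.

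As $\gamma$ varies, each weight space of $\cU$ forms an algebraic subbundle of a trivial bundle over $\CC^\times$. In particular $\cW\subset\cV_\alpha$ for every $\gamma$ and every simple root $\alpha$.

\subsection{}\label{reduced}
Call $A\in\pi$ \emph{reduced} if its top degree component $\bar A$ satisfies $\delta\bar A\ne0$. Since $\partial$ preserves degree, two reduced elements which agree modulo $\partial\pi$ have the same degree, and their top components agree modulo $\partial\pi$.

\begin{lemma}
Every element of $\cU$ of positive weight is congruent modulo $\partial\cU$ to zero or to a reduced element. Hence $\cU/\partial\cU\to\pi/\partial\pi$ is injective.
\end{lemma}

\begin{proof}
The top component $\bar A$ is a differential polynomial in the $y_i$, and $\delta\bar A=\sum_i(\delta\bar A/\delta y_i)\nabla y_i$. If this vanishes, so does each $\delta\bar A/\delta y_i$. Then $\bar A=\partial\bar B$ for some $B\in\cU$, and $A-\partial B$ has smaller degree. Now use induction.
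\end{proof}

\section{Local Integrals of Motion}

\subsection{Definitions}\label{iom}
Write $\oint A$ for the class of $A$ in $\pi/\partial\pi$, and say that it has \emph{spin} $s$ if $A$ has weight $s+1$. These classes form a Lie algebra, with $[\oint A,\oint B]=\oint A_{(0)}B$. For generic $\gamma$ and $s\ge1$, let $\cI^s$ be the spin $s$ part of
\[
(\cW/\partial\cW)\cap(\cV_{-\theta}/\partial\cV_{-\theta})\subset\pi/\partial\pi.
\]
In \cite{FF1} these two subspaces arise as kernels of screening operators: the first for the simple roots, the second for the affine node. Thus $\cI=\bigoplus_s\cI^s$ is the space of local integrals of motion of affine Toda theory.

\begin{theorem}[{\cite[\S4.7]{FF1}}]
For generic $\gamma$ the Lie algebra $\cI$ is abelian, and $\dim\cI^s$ is the number of $i$ with $e_i\equiv s\pmod h$.
\end{theorem}

By Lemma~\ref{reduced}, both subspaces form subbundles over $\CC^\times$ in each spin. As $\CC^\times$ is a smooth curve, their generic intersection extends uniquely to a subbundle. This defines $\cI^s$ for \emph{every} $\gamma$. It has the same dimension and lies in both subspaces, and $\cI$ is still abelian.

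\subsection{Modules}\label{modes}
We use Fourier modes on the cylinder. By Zhu's change of variable \cite[\S4.2]{Zh}, a graded $\cW$-module $M=\bigoplus_{n\ge0}M_n$ carries operators $A_m\colon M_n\to M_{n-m}$, linear in $A\in\cW$, which satisfy $1_m=\delta_{m,0}$, $(\partial A)_m=-mA_m$ and
\begin{align}
[A_m,B_n]&=\sum_{j\ge0}\frac{m^j}{j!}(A_{(j)}B)_{m+n},\label{eq:comm}\\
(A_{(-1)}B)_n&=\sum_{m<0}A_mB_{n-m}+\sum_{m\ge0}B_{n-m}A_m+\sum_{j\ge0}\beta_j\,(A_{(j)}B)_n.\label{eq:normal}
\end{align}
Here the $\beta_j$ are universal rational numbers. For the Virasoro algebra, $T_m=L_m-\delta_{m,0}\,c/24$.

We let $\oint A$ act by $A_0$. By Lemma~\ref{reduced} and \eqref{eq:comm}, $\cI$ then acts on each $M_n$ by commuting operators.

\subsection{Verma Modules}\label{verma}
Let $M$ be a Verma module of $\cW$, with arbitrary highest weight, \cite{Ar1}. We use only two of its properties: it is generated by a line $M_0=\CC v$, and $\sum_n(\dim M_n)t^n=\prod_{m\ge1}(1-t^m)^{-r}$.

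Let $F_eM$ be the span of the vectors $A^1_{m_1}\cdots A^k_{m_k}v$, where $m_j\in\ZZ$ and the degrees of $A^1,\ldots,A^k\in\cW$ add up to at most $e$. Put
\[
R=\CC[u_{i,m}:1\le i\le r,\ m\ge1],\qquad u_i(z)=\sum_{m\ge1}u_{i,m}z^m,
\]
and give $u_{i,m}$ level $m$ and degree $d_i$. For $A\in\cW^{\le d}$ the component $\bar A$ is a differential polynomial in the $P_i(x)$. Let $\bar A[u]\in R[[z]]$ be the result of substituting $u_i(z)$ for $P_i(x)$ and $z\,d/dz$ for $\partial$.

\begin{lemma}
There is an isomorphism $\gr M\cong R$, preserving level and degree, under which the map $\gr_eM\to\gr_{e+d}M$ induced by $A_{-m}$ is multiplication by the coefficient of $z^m$ in $\bar A[u]$.
\end{lemma}

\begin{proof}
By \eqref{eq:wick} and \eqref{eq:comm} the induced maps commute with each other, and by definition they generate $\gr M$ from $v$. If $d>0$ and $m\ge0$, the map induced by $A_m$ kills $v$, so it is zero. By \eqref{eq:wick}, the last sum in \eqref{eq:normal} does not contribute to the induced maps.

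Let $u_{i,m}$ act on $\gr M$ through $J^i_{-m}$. Induction on the length of a PBW monomial gives the stated formula for $A_{-m}$. So $\gr M$ is a quotient of $R$, and the two have the same dimension at each level.
\end{proof}

\section{Statement of Main Theorem}

\subsection{Notation}\label{notation}
Call $\gamma\in\CC^\times$ \emph{admissible} if $\fg$ is simply laced, or if $\sum_{\alpha>0}q_\alpha|\alpha|^2\ne0$. This excludes at most one value of $\gamma^2$, a positive rational number.

Let $M$ be a Verma module. By Lemma~\ref{verma}, the largest degree occurring at level $n$ is $hn$, and it is attained only by $u_{r,1}^n$. Let
\[
\psi_n\colon M_n\longrightarrow M_n/(M_n\cap F_{hn-1}M)\cong\CC
\]
be the quotient map, normalised so that $(J^r_{-1})^nv\mapsto1$.

Let $\mathcal P_n$ be the set of finite multisets of pairs $(i,m)\ne(r,1)$, with $1\le i\le r$ and $m\ge1$, whose second entries add up to at most $n$. Padding with copies of $(r,1)$ shows that $|\mathcal P_n|=\dim M_n$.

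\subsection{Main Result}\label{main}
The highest weight in the following statement is arbitrary.

\begin{theorem}
Let $\gamma$ be admissible. Then $\cI$ has a basis $\{I_{i,m}:1\le i\le r,\ m\ge1\}$, with $I_{i,m}$ of spin $hm-e_i$, such that the following hold for every Verma module $M$ and every $n\ge0$. Write $I_\lambda=\prod_{(i,m)\in\lambda}I_{i,m}$.
\begin{enumerate}
\item The functionals $\psi_n\circ I_\lambda$, for $\lambda\in\mathcal P_n$, form a basis of $M_n^*$.
\item The algebra generated by $\cI$ in $\End M_n$ is maximal commutative. The operators $I_\lambda$, for $\lambda\in\mathcal P_n$, form a basis of it.
\item Every joint eigenspace of $\cI$ in $M_n$ is a line, on which $\psi_n$ is non-zero.
\end{enumerate}
\end{theorem}

\section{Leading Terms of Integrals of Motion}

Throughout this section and the next, $\gamma$ is admissible.

\subsection{}\label{leading}
Let $I=\oint A\in\cI^s$. The component of $A$ of degree $s+1$ contains no derivatives, so it is a polynomial $f_I\in\CC[\fh]$. It depends only on $I$, and does so linearly. This section is devoted to the following statement.

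\begin{proposition}
If $I\in\cI^s$ is non-zero, then $\nabla f_I$ has no zero in $\fh_\reg$.
\end{proposition}

\subsection{}\label{Cb}
Put $k_\alpha=q_\alpha$, unless all the $q_\alpha$ vanish. That happens exactly when $\fg$ is simply laced and $\gamma=\pm1$, and then we put $k_\alpha=1$. For $x\in\fh_\reg$ and $b\in\fh$, define a symmetric operator $C_b$ on $\fh$ by
\[
C_b\,y=\sum_{\alpha>0}k_\alpha\frac{\alpha(b)\alpha(y)}{\alpha(x)}\,\alpha .
\]
By Schur's lemma,
\begin{equation}\label{eq:unit}
C_x\,y=C_y\,x=\kappa y,\qquad\kappa=\frac1r\sum_{\alpha>0}k_\alpha|\alpha|^2,
\end{equation}
and $\kappa\ne0$ by admissibility. Define evolutionary derivations of $\pi_\reg$ by
\[
Y_\alpha x=k_\alpha\frac{\alpha(x')}{\alpha(x)}\,\alpha,\qquad X_b=\sum_{\alpha>0}\alpha(b)Y_\alpha ,
\]
so that $X_bx=C_bx'$. We have $Y_{-\alpha}=-Y_\alpha$ and $wY_\alpha w^{-1}=Y_{w\alpha}$ for $w\in W$. Hence $wX_bw^{-1}=X_{wb}$.

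\begin{lemma}
Let $A\in\cW$ be a reduced representative of an element of $\cI^s$, and put $G=\delta\bar A$. Then
\begin{equation}\label{eq:conserved}
X_bG=C_b\,\partial G\qquad\text{for all }b\in\fh.
\end{equation}
\end{lemma}

\begin{proof}
Let $d$ be the degree of $A$. In this proof $\equiv$ means equality modulo $\pi^{\le d-2}$. Suppose first that $k_\alpha=q_\alpha$.

For every root $\alpha$ and every $B\in\cV_\alpha^{\le d}$ we have
\begin{equation}\label{eq:rankone}
(1-\sigma_\alpha)B\equiv2Y_\alpha\bar B.
\end{equation}
Indeed, the two sides are equal to $2q_\alpha\alpha(x')$ on the generator $T_\alpha$, and vanish on the other generators. Both commute with $\partial$. The formula passes to PBW monomials by \eqref{eq:wick} and the Leibniz rule.

Take a reduced expression $\sigma_\theta=\sigma_1\cdots\sigma_l$ in simple reflections, and write
\[
1-\sigma_\theta=\sum_{j=1}^l\sigma_1\cdots\sigma_{j-1}(1-\sigma_j).
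\]
The element $A$ lies in $\cV_\alpha$ for each simple root $\alpha$, and $\bar A$ is $W$-invariant. The inversions of $\sigma_\theta$ are the positive roots which are not orthogonal to $\theta$. So \eqref{eq:rankone} gives
\[
(1-\sigma_\theta)A\equiv2\sum_{\alpha>0,\ \alpha(\theta)>0}Y_\alpha\bar A.
\]
By Lemma~\ref{reduced}, $\oint A$ also has a reduced representative $B\in\cV_{-\theta}$. It has degree $d$, and $\bar B-\bar A\in\partial\pi$. By \eqref{eq:rankone}, $(1-\sigma_\theta)B\equiv-2Y_\theta\bar B$. Now $\theta(\theta)=2$, while $\alpha(\theta)\in\{0,1\}$ for all other positive roots. Therefore
\begin{equation}\label{eq:difference}
(1-\sigma_\theta)(A-B)\equiv2X_\theta\bar A+2Y_\theta(\bar B-\bar A).
\end{equation}
The left side is a total derivative, hence so is its component of degree $d-1$. The last term on the right lies in $\partial\pi_\reg$. We conclude that
\begin{equation}\label{eq:theta}
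\delta(X_\theta\bar A)=0.
\end{equation}

Now suppose that $\fg$ is simply laced and $\gamma=\pm1$. The common value $q$ of the $q_\alpha$ is a local coordinate at this point. Choose $B$ as before. Since $\cI^s$ is a subbundle, we can extend $A$ and $B$ to local sections $A(q)$ of $\cW$ and $B(q)$ of $\cV_{-\theta}$ with $A(q)-B(q)\in\partial\pi$. Write
\[
A(q)=A^\flat(q)+qA^\sharp(q),
\]
where $A^\flat(q)$ has the same coefficients as $A$ in the basis of PBW monomials, and decompose $B(q)$ in the same way.

At $q=0$ each $\sigma_\alpha$ fixes $\cV_\alpha$ pointwise, so $\sigma_\theta$ fixes $A^\sharp(0)$ and $B^\sharp(0)$. Hence
\[
\lim_{q\to0}q^{-1}(1-\sigma_\theta)\bigl(A^\flat(q)-B^\flat(q)\bigr)=\lim_{q\to0}q^{-1}(1-\sigma_\theta)\bigl(A(q)-B(q)\bigr)\in\partial\pi.
\]
The elements $A^\flat(q)$ and $B^\flat(q)$ have degree $d$, with top components $\bar A$ and $\bar B$. So the computation leading to \eqref{eq:difference} applies to them, and dividing it by $q$ replaces each $q_\alpha$ by $1=k_\alpha$. This proves \eqref{eq:theta} in the remaining case.

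Since $\bar A$ is $W$-invariant and the orbit of $\theta$ spans $\fh$, we get $\delta(X_b\bar A)=0$ for all $b$. For an evolutionary derivation $X$ one has
\[
\delta(X\bar A)=X(\delta\bar A)+\ell^\dagger(\delta\bar A),
\]
where $\ell$ is the linearisation of $Xx$ and $\ell^\dagger$ is its formal adjoint. Here $X_bx=\partial\sum_{\alpha>0}k_\alpha\alpha(b)\log\alpha(x)\,\alpha$. So $\ell(y)=\partial(C_by)$ and $\ell^\dagger=-C_b\partial$, which gives \eqref{eq:conserved}.
\end{proof}

\subsection{}\label{noderiv}
Next we show that \eqref{eq:conserved} has no polynomial solutions involving derivatives.

\begin{lemma}
Let $G\in\fh\otimes\pi$ satisfy \eqref{eq:conserved}. If all its monomials have exactly $g$ derivatives, where $g\ge1$, then $G=0$.
\end{lemma}

\begin{proof}
Fix $x\in\fh_\reg$, and regard $G$ as a polynomial in $x',\ldots,x^{(N)}$. Carry out the differentiations in \eqref{eq:conserved} and then set $b=x$. By \eqref{eq:unit}, each coordinate of $G$ is killed by the vector field $Z$ with
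\[
Zx^{(m)}=\sum_{\alpha>0}k_\alpha\Bigl(\alpha(x^{(m+1)})-\alpha(x)\,\partial^{m+1}\log\alpha(x)\Bigr)\alpha\qquad(m\ge0).
\]
Apply $\partial^m$ to $\alpha(x')=\alpha(x)\,\partial\log\alpha(x)$. This shows that $Zx=0$, that $Zx'=C_{x'}x'$, and that for $m\ge2$
\[
Zx^{(m)}=(m+1)\,C_{x'}x^{(m)}+\bigl(\text{a polynomial in }x',\ldots,x^{(m-1)}\bigr).
\]
Let $Z_0$ be the vector field obtained by dropping the bracketed terms.

Suppose that some coordinate of $G$ is non-zero. Order the multidegrees in $(x^{(N)},\ldots,x'')$ lexicographically, and let $H\ne0$ be the part of this coordinate of largest multidegree. The field $Z_0$ preserves the multidegree and $Z-Z_0$ lowers it, so $Z_0H=0$.

Write $x'=tx+y$, with $y$ in a fixed complement to $\CC x$. By \eqref{eq:unit},
\[
C_{x'}x'=\kappa t^2x+2\kappa ty+C_yy,\qquad C_{x'}x^{(m)}=\kappa t\,x^{(m)}+C_yx^{(m)}.
\]
Thus, up to terms that raise the degree in $y$, the field $Z_0$ equals $\kappa tE$. Here $E$ is the Euler operator for which $t$, $y$ and $x^{(m)}$, $m\ge2$, have weights $1$, $2$ and $m+1$.

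It follows that $E$ kills the part of $H$ of lowest degree in $y$. But $E$ multiplies every non-constant monomial by a positive integer, and $H$ has no constant term because $g\ge1$. This contradiction shows that $G$ vanishes for every $x\in\fh_\reg$.
\end{proof}

\subsection{}
The two lemmas combine to give the result of this section.

\begin{proof}[Proof of Proposition~\ref{leading}]
Choose a reduced representative $A\in\cW$ of $I$, of degree $d$. Then $G=\delta\bar A$ is non-zero, and all its monomials have $s+1-d$ derivatives. By Lemmas~\ref{Cb} and~\ref{noderiv}, $d=s+1$. So $\bar A=f_I$ and $G=\nabla f_I\ne0$.

Let $S$ be the Hessian of $f_I$. Equation \eqref{eq:conserved} now reads $SC_b=C_bS$. Apply both sides to the vector $x$, using \eqref{eq:unit} and Euler's identity $Sx=sG$. We obtain
\[
\kappa\,Sb=s\,C_bG\qquad\text{for all }b\in\fh.
\]
As $Sb$ is the derivative of $G$ in the direction $b$, the function $G$ satisfies a homogeneous linear differential equation along every path in $\fh_\reg$. This space is connected, so if $G$ vanished at one point of it then $G$ would vanish identically.
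\end{proof}

\section{Cyclicity from Dispersionless Flows}

\subsection{}\label{flows}
Let $M$ be a Verma module and let $I=\oint A\in\cI^s$, with $A\in\cW$. By \ref{wick}, the element $K^i=A_{(0)}J^i$ lies in $\cW^{\le d_i+s-1}$, and
\begin{equation}\label{eq:K}
\bar K^i=\bigl(\nabla P_i(x),\ \partial\,\nabla f_I(x)\bigr).
\end{equation}
Define a derivation $D_I$ of $R$ by $D_Iu_i(z)=\bar K^i[u]$. It preserves level and raises degree by $s-1$.

\begin{lemma}
If $s\ge2$, then $I$ maps $F_eM$ into $F_{e+s-1}M$, and the induced operator on $\gr M=R$ is $D_I$.
\end{lemma}

\begin{proof}
By Lemma~\ref{verma}, $F_eM$ is spanned by the vectors $J^{i_1}_{-m_1}\cdots J^{i_k}_{-m_k}v$ with $\sum_jd_{i_j}\le e$. By \eqref{eq:comm}, $[I,J^i_{-m}]=K^i_{-m}$. Move $I$ to the right in such a vector, and apply Lemma~\ref{verma} to the commutator terms. The remaining term involves $Iv\in\CC v$, so it lies in $F_eM\subset F_{e+s-2}M$.
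\end{proof}

\begin{example}
For the Virasoro algebra, $u_m$ is the symbol of $L_{-m}$. The charge $I_{2k-1}$ induces the flow $u\mapsto(2k-1)\,z\frac{d}{dz}u^k$ of the dispersionless KdV hierarchy. At the arc $u(z)=z$ it takes the value $k(2k-1)z^k$.
\end{example}

\subsection{The Coxeter Arc}\label{arc}
Let $o$ be the point of $\operatorname{Spec}R$ at which $u_{r,1}=1$ and all the other coordinates vanish. By \ref{roots}, it is the arc
\[
u_i(z)=P_i(z^{1/h}\Lambda).
\]

\begin{proposition}
There is a basis $I_{i,m}$ of $\cI$, with $I_{i,m}$ of spin $hm-e_i$, whose derivations $D_{i,m}$ satisfy $(D_{i,m}u_{j,l})(o)=\delta_{ij}\delta_{ml}$.
\end{proposition}

\begin{proof}
Let $I\in\cI^s$. Substituting $x=z^{1/h}\Lambda$ and $\partial=z\,d/dz$ in \eqref{eq:K} gives
\[
\bigl(D_Iu_i(z)\bigr)(o)=\frac sh\,\bigl(\nabla P_i(\Lambda),\nabla f_I(\Lambda)\bigr)\,z^{(s+e_i)/h}.
\]
The left side contains only integer powers of $z$. So the value of $D_I$ at $o$ lies in the span $V_s$ of those $\partial/\partial u_{i,m}$ for which $hm-e_i=s$.

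The $\nabla P_i(\Lambda)$ form a basis of $\fh$. Hence Proposition~\ref{leading} shows that the resulting linear map $\cI^s\to V_s$ is injective. The two spaces have the same dimension, by Theorem~\ref{iom} and the relation $e_i+e_{r+1-i}=h$.
\end{proof}

\subsection{}
We use this basis to finish the argument. Note that $I_{i,m}$ has spin at least $2$ unless $(i,m)=(r,1)$.

\begin{proof}[Proof of Theorem~\ref{main}]
(1) Since $|\mathcal P_n|=\dim M_n$, it suffices to show that no non-zero $\xi\in M_n$ is killed by all the $\psi_n\circ I_\lambda$. Let $\phi\in R$ be the symbol of $\xi$. It is non-zero, of level $n$, and homogeneous of some degree $e$. Each monomial of level $n$ is uniquely the product of a power of $u_{r,1}$ and a monomial $u_\mu=\prod_{(i,m)\in\mu}u_{i,m}$ with $\mu\in\mathcal P_n$. Let $\phi_\mu$ be the corresponding coefficient of $\phi$. Choose $\lambda$ with $\phi_\lambda\ne0$ and with the least possible number $k$ of elements.

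Let $\mathfrak m\subset R$ be the maximal ideal of $o$. Then $\phi\in\mathfrak m^k$, and modulo $\mathfrak m^{k+1}$ it equals the sum of the $\phi_\mu u_\mu$ over the $\mu$ with $k$ elements. By Proposition~\ref{arc}, $D_{i,m}$ induces $\partial/\partial u_{i,m}$ on $\bigoplus_j\mathfrak m^j/\mathfrak m^{j+1}$. So if $D_\lambda=\prod_{(i,m)\in\lambda}D_{i,m}$, then $(D_\lambda\phi)(o)$ is a positive integer multiple of $\phi_\lambda$, and is non-zero.

Thus $u_{r,1}^n$ occurs in the homogeneous polynomial $D_\lambda\phi$, which must have degree $hn$. By Lemma~\ref{flows},
\[
\psi_n(I_\lambda\xi)=(D_\lambda\phi)(o)\ne0.
\]

(2) The $I_\lambda$ are linearly independent by (1). Let $Q\in\End M_n$ commute with $\cI$. By (1) there is a linear combination $Q'$ of the $I_\lambda$ with $\psi_n(Q-Q')=0$. Then $\psi_nI_\lambda(Q-Q')=\psi_n(Q-Q')I_\lambda=0$ for all $\lambda$, so $Q=Q'$. Hence the commutant of $\cI$ is spanned by the $I_\lambda$, and it equals the algebra generated by $\cI$.

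(3) If a joint eigenvector were killed by $\psi_n$, it would be killed by every $\psi_n\circ I_\lambda$, contrary to (1). So $\psi_n$ is injective on each joint eigenspace.
\end{proof}

\section{Unitary Modules and Quantum KdV}

\subsection{}\label{unitary}
Let $\fh_\RR$ be the real span of the roots. Let $*$ be the antilinear ring automorphism of $\pi$ with $a(x^{(m)})^*=(-1)^ma(x^{(m)})$ for $a\in\fh_\RR$. It is the composite of an antilinear automorphism of the vertex algebra with the operator $(-1)^{\text{weight}}$. So it takes graded vertex subalgebras to graded vertex subalgebras.

Assume that all the $q_\alpha$ lie in $i\RR$. This means that $\gamma$ is purely imaginary or, in the simply laced case, lies on the unit circle. All such $\gamma$ are admissible. We have $T_\alpha^*=T_\alpha$, so $*$ preserves each $\cV_\alpha$. It therefore preserves $\cW$ and $\cI$ for generic $\gamma$ in this set, and by continuity for all $\gamma$ in it. As usual, a $\cW$-module is \emph{unitary} if it has a positive definite Hermitian form for which $A_m^\dagger=(A^*)_{-m}$.

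\begin{theorem}
On every unitary Verma module of $\cW$, the local integrals of motion have simple joint spectrum.
\end{theorem}

\begin{proof}
On each level they form a commuting family closed under adjoints, so they are simultaneously diagonalisable. Each joint eigenspace in a level is a line, by Theorem~\ref{main}(3). Different levels are separated by the integral of spin $1$, which is the grading operator up to a shift and a scalar.
\end{proof}

\subsection{Fock Modules}\label{fock}
For $\nu\in\fh$, let $\pi_\nu$ be the Fock module of $\pi$ on which $a(x)_0$ acts by $a(\nu)$. If $\nu\in\fh_\RR$, its standard Hermitian form is positive definite and satisfies $A_m^\dagger=(A^*)_{-m}$ for all $A\in\pi$.

\begin{corollary}
Suppose that $\gamma\notin\RR$ and that all $q_\alpha$ lie in $i\RR$. Then $\cI$ has simple joint spectrum on $\pi_\nu$ for every $\nu\in\fh_\RR$.
\end{corollary}

\begin{proof}
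The Verma module of $\cW$ with the same highest weight as $\pi_\nu$ is the Drinfeld--Sokolov reduction of an affine Verma module. By the Kac--Kazhdan criterion \cite{KK}, the latter is irreducible unless
\[
\alpha(\nu)=l/\gamma-j\gamma|\alpha|^2/2
\]
for some root $\alpha$ and integers $j\ge1$, $l\ge0$. The right side is never real. The reduction of an irreducible highest weight module is irreducible or zero, \cite{Ar1}, so our Verma module is irreducible. It therefore embeds in $\pi_\nu$, and the two have the same character. Now apply Theorem~\ref{unitary}.
\end{proof}

\subsection{The Virasoro Algebra}\label{vir}
From now on $\fg=\mathfrak{sl}_2$, with positive root $\alpha$. Then $\cW=\cV_\alpha$ is the Virasoro vertex algebra, with generator $T=T_\alpha$ and central charge
\[
c=1-24q_\alpha^2=1-6(\gamma-\gamma^{-1})^2.
\]
Every $c\in\CC$ arises, and every $\gamma$ is admissible. By Proposition~\ref{leading}, the line $\cI^{2k-1}$ has a unique element $I_{2k-1}=\oint(T^k+\cdots)$. These are the quantum KdV charges. The functional $\psi_n$ is the coefficient of $L_{-1}^nv$, so Theorem~\ref{main} gives the first two statements of \ref{intro:results}.

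The reflection $\sigma_\alpha$ exchanges $\cV_\alpha$ and $\cV_{-\alpha}$, so it preserves $\cI$. It fixes the leading terms, and hence it fixes each $I_{2k-1}$. This has two consequences.

First, $\sigma_\alpha$ induces a linear isomorphism $\pi_\nu\to\pi_{-\nu}$ which intertwines the charges.

Second, the coefficients of $I_{2k-1}$ in a monomial basis of $\cW/\partial\cW$ depend only on $q_\alpha^2$. They are regular functions of $\gamma\in\CC^\times$, so they are polynomials in $c$.

\subsection{}\label{irreducible}
The first of these consequences lets us pass from Verma modules to irreducible modules.

\begin{theorem}
\begin{enumerate}
\item Suppose that $c$ is not of the form $1-6(a-b)^2/ab$ with $a,b$ positive integers. Then for every $\Delta\in\CC$, each joint eigenspace of the charges in $L(c,\Delta)$ is a line.
\item Suppose that $c>1$ and $\Delta\ge0$, or that $c=1$ and $4\Delta$ is positive and not the square of an integer. Then the charges have simple joint spectrum on $L(c,\Delta)$. At level $n$ this already holds for $I_3,\ldots,I_{2n-1}$.
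\end{enumerate}
\end{theorem}

\begin{proof}
(1) The hypothesis says that $\gamma^2$ is not a positive rational number. We use three standard facts about Fock modules, see \cite{IK}. The highest weight of $\pi_\nu$ is $\alpha(\nu)^2/4+(c-1)/24$. Its contragredient module is $\pi_{-\nu}$. And $\pi_\nu$ is a Verma module unless $\alpha(\nu)=l/\gamma-j\gamma$ for some positive integers $j,l$.

Choose $\nu$ so that $\pi_{\pm\nu}$ have highest weight $\Delta$. If both $\alpha(\nu)$ and $-\alpha(\nu)$ had the exceptional form, then $\gamma^2$ would be a positive rational number. So we may assume that $\pi_\nu\cong M(c,\Delta)$. Then $\pi_{-\nu}$ is the contragredient Verma module, which contains $L(c,\Delta)$ as a submodule. By \ref{vir} we obtain a graded embedding
\[
L(c,\Delta)\hookrightarrow\pi_{-\nu}\cong\pi_\nu\cong M(c,\Delta)
\]
which intertwines the charges. Now apply Theorem~\ref{main}(3).

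(2) These modules are unitary, so the charges are simultaneously diagonalisable. For $c>1$ we apply (1). In the other case $L(c,\Delta)=M(c,\Delta)$ by the Kac determinant formula, and we apply Theorem~\ref{unitary}. Finally, by Theorem~\ref{main}(2), every charge acts on $M(c,\Delta)_n$ as a polynomial in $I_3,\ldots,I_{2n-1}$, and so it does on the quotient $L(c,\Delta)_n$.
\end{proof}

\subsection{}
We end by recording that the KdV eigenbasis can be continued throughout the unitary region, with no crossing of joint eigenvalues. Identify the spaces $M(c,\Delta)_n$ with each other by means of their PBW bases.

\begin{corollary}
For each $n$ there are $p(n)$ real analytic vector-valued functions $\xi_j(c,\Delta)$ on $\{c>1,\ \Delta>0\}$, unique up to order, which at every point form an orthogonal joint eigenbasis of $M(c,\Delta)_n$ with $\psi_n(\xi_j)=1$. At no point do two of them have the same eigenvalues for $I_3,\ldots,I_{2n-1}$.
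\end{corollary}

\begin{proof}
On this region $M(c,\Delta)$ is irreducible and unitary, and by \ref{vir} the charges depend polynomially on $(c,\Delta)$. By Theorem~\ref{irreducible}(2), near any given point some real linear combination of $I_3,\ldots,I_{2n-1}$ has distinct eigenvalues. So the eigenlines are orthogonal, vary analytically, and form a covering space of the region. The region is simply connected, so the covering is trivial. Theorem~\ref{main}(3) allows us to normalise by $\psi_n=1$.
\end{proof}

\end{document}
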